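\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,margin=1.08in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\mult}{\operatorname{mult}}

\title{A Seshadri criterion for syzygies of smooth projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

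\begin{document}

\begin{abstract}
Let $L$ be a line bundle on a smooth complex projective variety $X$ of dimension $n\geq2$, and put $\kappa_p=1+\frac n2(p+1)^{n/(n+1)}$. We prove that $L$ satisfies property $N_p$ whenever $L-\kappa_pK_X$ is ample with global Seshadri constant greater than $n(n+1)(p+1)$. If $-K_X$ is nef, a bound $np+o(p)$ on the Seshadri constant of $L$ itself suffices. This extends a theorem of Lazarsfeld--Pareschi--Popa, with the same leading term, from abelian varieties to all Calabi--Yau, hyperk\"ahler and Fano manifolds. On these manifolds we also obtain a criterion for $N_p$ in terms of the degrees of subvarieties. The main step bounds the Seshadri constant of the diagonal of $X\times X$ in terms of $K_X$ and the Seshadri constants of points.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$ and let $A$ be an ample $\RR$-divisor class. Its global Seshadri constant is
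\[
\eps(A)=\inf_{x\in\Gamma\subset X}\frac{A\cdot\Gamma}{\mult_x\Gamma},
\]
where $\Gamma$ runs over irreducible curves. If $A$ is a line bundle, Demailly's criterion says that $K_X+A$ is free when $\eps(A)>n$ and very ample when $\eps(A)>2n$ \cite{Dem92}. Laface used this mechanism, along a fiber instead of a point, to prove Fujita's freeness conjecture for projectivized toric vector bundles \cite{Laface}. A proof of that conjecture for all varieties has since appeared \cite{OpenAI}.

Much less is known about the equations of $X$. Recall that an ample line bundle $L$ satisfies $N_0$ if it embeds $X$ as a projectively normal variety. It satisfies $N_p$ if, in addition, the ideal of $X$ is generated by quadrics whose first $p-1$ modules of syzygies are linear \cite{Green}. Ein--Lazarsfeld proved $N_p$ for $K_X+(n+1+p)A$ with $A$ very ample \cite{EL}, and Bangere--Lacini treat the case where $A$ is ample and free \cite{BL}. For $A$ merely ample, Mukai's conjectural bound was recently disproved by Caucci--Park \cite{CP}. An analogue of Demailly's criterion is known on abelian varieties. Following Hwang--To \cite{HT}, Lazarsfeld--Pareschi--Popa showed that there $\eps(L)>n(p+2)$ implies $N_p$ \cite{LPP}. Their proof uses the group law to pass from a point to the diagonal.

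We prove such a criterion on every smooth projective variety. Throughout, $n\geq2$, $p\geq0$, and
\[
\kappa_p=1+\frac n2\,(p+1)^{n/(n+1)}.
\]

\begin{maintheorem}
\label{thm:main}
Let $L$ be a line bundle on a smooth complex projective $n$-fold $X$. If $L-\kappa_pK_X$ is ample and
\[
\eps(L-\kappa_pK_X)>n(n+1)(p+1),
\]
then $L$ is very ample and satisfies $N_p$.
\end{maintheorem}

The hypothesis depends only on the numerical class of $L$, which may be primitive. The same method gives the Koszul property and a nefness theorem for the cotangent bundle; see Corollaries~\ref{cor:koszul} and~\ref{cor:cotangent}. It also shows that $(\lfloor n/2\rfloor+2)K_X+mA$ is normally generated for every ample line bundle $A$, once $m$ exceeds a constant depending only on $n$; see Corollary~\ref{cor:uniform}. Since $\kappa_0>1$, the theorem does not settle Fujita's very ampleness conjecture.

The substitute for the group law is a degree computation. Given two maps from a curve to $X$, the jets along both maps form a vector bundle on the curve. Its degree is nonnegative, and it drops each time the two maps meet. This produces a nef class on the blow-up of the diagonal, to which Kawamata--Viehweg vanishing applies.

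When $-K_X$ is nef, the canonical class disappears from the criterion and the Seshadri constant can be estimated by intersection numbers. Put
\[
\mu(L)=\inf_V\,(L^{\dim V}\cdot V)^{1/\dim V},
\]
where $V$ runs over irreducible subvarieties of positive dimension.

\begin{maintheorem}
\label{thm:CY}
Let $X$ be a smooth complex projective $n$-fold with $-K_X$ nef, and let $L$ be an ample line bundle.
\begin{enumerate}
\item Put $\tau=(p+1)^{-1/n}$. Then $L$ satisfies $N_p$ if
\[
\eps(L)>n(p+1)\cdot\frac{(n+1)(1+\tau)}{n+1-(n-1)\tau}.
\]
\item One has $(2n)^{-6n}\mu(L)\leq\eps(L)\leq\mu(L)$. In particular, $L$ satisfies $N_p$ if
\[
\mu(L)\geq(2n)^{6n+2}(p+1).
\]
\end{enumerate}
\end{maintheorem}

The fraction in (1) is at most $n+1$ and tends to $1$ as $p\to\infty$. The linear growth in $p$ is optimal in both parts; see Section~\ref{sec:sharp}.

\section{Proof of Theorem 1}

\subsection{Jets along two maps}

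Let $Y=\Bl_\Delta(X\times X)$, with exceptional divisor $E$ and projections $\pi_1,\pi_2\colon Y\to X$. Both projections are smooth, with fiber $\Bl_xX$ over $x$. Projective bundles parametrize quotients, so $E=\PP(\Omega_X)$ and $\OO_E(-E)=\OO(1)$.

For a line bundle $D$ on $X$ and $a\geq1$, let $J_a(D)$ be the jet bundle with fibers $D\otimes\OO_X/\mm_x^a$. It is filtered with quotients $\Sym^i\Omega_X\otimes D$ for $0\leq i<a$, so
\begin{equation}
\label{eq:c1}
c_1(J_a(D))=\binom{n+a-1}{n}D+\binom{n+a-1}{n+1}K_X.
\end{equation}
For $1\leq a\leq b$, put
\[
\ell(a,b)=\sum_{\gamma\in\mathbb Z_{\geq0}^{n-1}}(a-|\gamma|)_+\,(b-|\gamma|)_+,
\]
where $u_+=\max\{u,0\}$. Using $u^2=\binom{u+1}2+\binom u2$ and counting lattice points in simplices, we find
\begin{equation}
\label{eq:ell}
\ell(a,b)=(b-a)\binom{n+a-1}{n}+\binom{n+a}{n+1}+\binom{n+a-1}{n+1}.
\end{equation}

\begin{lemma}[Degree estimate]
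\label{lem:degree}
Let $h\colon C\to Y$ be a morphism from a smooth connected projective curve, and put $f=\pi_1h$ and $g=\pi_2h$. Assume that one of the following holds for some $c\in C$.
\begin{enumerate}
\item The points $x=f(c)$ and $y=g(c)$ are distinct, and $H^0(X,D)\to D\otimes\OO_X/\mm_x^a\mm_y^b$ is surjective.
\item One has $h(C)\subset E$, and $H^0(X,D)\to D\otimes\OO_X/\mm_{f(c)}^{a+b}$ is surjective.
\end{enumerate}
Then
\[
\ell(a,b)\deg h^*E\leq\deg f^*J_a(D)+\deg g^*J_b(D).
\]
\end{lemma}

\begin{proof}
Let $I_f$ and $I_g$ be the ideals of the graphs of $f$ and $g$ in $C\times X$. For an ideal $\mathfrak a$ whose zero scheme is finite over $C$, let $F(\mathfrak a)$ be the direct image on $C$ of $D\otimes\OO_{C\times X}/\mathfrak a$. Thus $F(I_f^a)=f^*J_a(D)$ and $F(I_g^b)=g^*J_b(D)$. We use the fact that a vector bundle on $C$ which is generated at one point by global sections has nonnegative degree.

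In case (1), consider the exact sequence
\[
0\longrightarrow F(I_f^a\cap I_g^b)\longrightarrow F(I_f^a)\oplus F(I_g^b)\longrightarrow F(I_f^a+I_g^b)\longrightarrow0.
\]
The first term is torsion free and is generated at $c$ by $H^0(X,D)$, so its degree is nonnegative. It remains to show that the last term has length $\ell(a,b)\deg h^*E$.

Let $w$ be a local parameter at a point of multiplicity $e>0$ in $h^*E$. Take local coordinates on $X$, translate them by $f(w)$, and make a linear change over $\CC[[w]]$. We may then write
\[
I_f=(z_1,z_2,\dots,z_n),\qquad I_g=(z_1-w^e,z_2,\dots,z_n).
\]
Put $z_0=z_1-w^e$ and $z'=(z_2,\dots,z_n)$. The ring $\CC[[w,z_1,z']]$ is free of rank $e$ over $\CC[[z_0,z_1,z']]$. In the smaller ring, the monomials outside $(z_1,z')^a+(z_0,z')^b$ are the $z_1^iz_0^jz'^\gamma$ with $i+|\gamma|<a$ and $j+|\gamma|<b$. There are $\ell(a,b)$ of them. The local length is therefore $e\,\ell(a,b)$, as required.

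In case (2) we have $f=g$, and $h$ corresponds to an exact sequence
\[
0\longrightarrow S\longrightarrow f^*\Omega_X\longrightarrow Q\longrightarrow0,
\]
where $Q$ is a line bundle of degree $-\deg h^*E$. Let $I'$ be the kernel of $I_f\to I_f/I_f^2=f^*\Omega_X\to Q$, and set $\mathfrak a=(I')^aI_f^{b-a}$. In suitable local coordinates along the graph, $I_f=(z_1,z')$ and $I'=(z_1^2,z')$. Put $u_j=(a-j)_+$ and $v_j=(b-j)_+$. The monomials outside $\mathfrak a$ are the $z_1^iz'^\gamma$ with $i<u_{|\gamma|}+v_{|\gamma|}$. In particular, $F(\mathfrak a)$ is locally free. It is a quotient of $f^*J_{a+b}(D)$, so it is generated at $c$ and has nonnegative degree.

Filter $F(\mathfrak a)$ by the powers of $I_f$, and filter each $\Sym^d f^*\Omega_X$ by the powers of $S$. The resulting quotients of $F(\mathfrak a)$ are
\[
Q^{\otimes i}\otimes\Sym^jS\otimes f^*D,\qquad 0\leq i<u_j+v_j.
\]
The bundles $f^*J_a(D)$ and $f^*J_b(D)$ have the same description, with ranges $i<u_j$ and $i<v_j$. Since $\binom{u+v}2=\binom u2+\binom v2+uv$, we obtain
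\[
0\leq\deg F(\mathfrak a)=\deg f^*J_a(D)+\deg f^*J_b(D)+\ell(a,b)\deg Q.
\]
This is the assertion.
\end{proof}

\subsection{Nefness after blowing up the diagonal}

\begin{proposition}[Seshadri estimate for the diagonal]
\label{prop:diagonal}
Let $H$ be an ample $\RR$-class with $\eps(H)\geq1$, and let $0<\tau\leq1$. Put $\rho=n+1-(n-1)\tau$ and
\[
B_1=\frac{\tau K_X+(n+1)(1+\tau)H}{\rho},\qquad
B_2=\frac{K_X+(n+1)(1+\tau)H}{\rho\,\tau^n}.
\]
Then $\pi_1^*B_1+\pi_2^*B_2-E$ is nef on $Y$.
\end{proposition}

\begin{proof}
Adding an ample class to $H$ does not decrease $\eps(H)$, and the nef cone is closed. We may therefore assume that $H$ is rational. Fix $h\colon C\to Y$ as in Lemma~\ref{lem:degree}, and rational numbers $0<s\leq t$ with $s+t<1$.

For every $x\in X$, the class $H-(s+t)E_x$ is ample on $\Bl_xX$. For $x\neq y$, the blow-up at both points embeds in $\Bl_xX\times\Bl_yX$, so
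\[
H-sE_x-tE_y=\frac s{s+t}\bigl(H-(s+t)E_x\bigr)+\frac t{s+t}\bigl(H-(s+t)E_y\bigr)
\]
is ample on it. By Serre vanishing, Lemma~\ref{lem:degree} applies to $D=kH$, $a=ks$ and $b=kt$ for all sufficiently large and divisible $k$. Divide its inequality by $k^{n+1}/(n+1)!$ and let $k\to\infty$. By \eqref{eq:c1} and \eqref{eq:ell},
\begin{multline*}
s^n\bigl((n+1)t-(n-1)s\bigr)\deg h^*E\\
\leq s^n\deg f^*\bigl((n+1)H+sK_X\bigr)+t^n\deg g^*\bigl((n+1)H+tK_X\bigr).
\end{multline*}
Now let $(s,t)$ tend to $\bigl(\frac{\tau}{1+\tau},\frac1{1+\tau}\bigr)$ and divide by $s^nt\rho$. The result is $\deg h^*E\leq\deg f^*B_1+\deg g^*B_2$.
\end{proof}

Taking $\tau=1$ and restricting to $E$ gives the following. We use the notation for twisted bundles from \cite[Section~6.2]{PAG}.

\begin{corollary}[Cotangent bundle]
\label{cor:cotangent}
If $H$ is an ample $\QQ$-class with $\eps(H)\geq1$, then $\Omega_X\langle K_X+2(n+1)H\rangle$ is nef.
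\end{corollary}

\subsection{Vanishing for kernel bundles}

For a globally generated line bundle $L$, let $M_L$ be the kernel of the evaluation map $H^0(X,L)\otimes\OO_X\to L$. If $L$ is also ample, it satisfies $N_p$ as soon as $H^1(X,\bigwedge^jM_L\otimes L^{\otimes q})=0$ for $1\leq j\leq p+1$ and $q\geq1$ \cite[Section~1]{EL}. In characteristic zero it is thus enough to prove
\begin{equation}
\label{eq:green}
H^1\bigl(X,M_L^{\otimes j}\otimes L^{\otimes q}\bigr)=0\qquad(1\leq j\leq p+1,\ q\geq1).
\end{equation}

\begin{proposition}
\label{prop:vanishing}
Let $B_1$ and $B_2$ be $\RR$-classes such that $P=\pi_1^*B_1+\pi_2^*B_2-E$ is nef. Suppose that
\[
L-K_X-n(p+1)B_1\qquad\text{and}\qquad L-K_X-nB_2
\]
are ample. Then $L$ is globally generated and \eqref{eq:green} holds.
\end{proposition}

\begin{proof}
Restricting $P$ to the fibers of the two projections shows that $B_i-E_x$ is nef on $\Bl_xX$ for all $x$. In particular, $B_1$ and $B_2$ are nef. On $\Bl_xX$ we have
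\[
L-E_x=K_{\Bl_xX}+(L-K_X-nB_2)+n(B_2-E_x),
\]
so $L-E_x$ has no higher cohomology by Kawamata--Viehweg vanishing. Hence $L$ is globally generated and $R\pi_{1*}\OO_Y(\pi_2^*L-E)=M_L$.

Let $W=Y\times_X\dots\times_XY$ be the $j$-fold fiber product with respect to $\pi_1$. It is smooth, and it maps birationally to $X^{j+1}$ by $(r_0,r_1,\dots,r_j)$. Here $r_0$ is the structure map and $r_i$ is induced by $\pi_2$ on the $i$-th factor. Let $E_i$ and $P_i$ be the pull-backs of $E$ and $P$ from that factor. Then $K_W=\sum_{i=0}^jr_i^*K_X+(n-1)\sum_{i=1}^jE_i$. Put
\[
N=q\,r_0^*L+\sum_{i=1}^j(r_i^*L-E_i).
\]
The K\"unneth formula gives $H^1(W,N)=H^1(X,M_L^{\otimes j}\otimes L^{\otimes q})$. Moreover,
\[
N-K_W=r_0^*(qL-K_X-njB_1)+\sum_{i=1}^jr_i^*(L-K_X-nB_2)+n\sum_{i=1}^jP_i.
\]
Since $L$ and $B_1$ are nef, all the classes in parentheses are ample. Thus $N-K_W$ is nef and big, and $H^1(W,N)=0$.
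\end{proof}

\subsection{The syzygy theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $A=L-\kappa_pK_X$ and $H=A/\eps(A)$. Every curve has $H$-degree at least $1$, so $K_X+(n+1)H$ is nef by the cone theorem. Since $\eps(A)>n(n+1)(p+1)\geq(n+1)\kappa_p$, the class $L=\kappa_pK_X+\eps(A)H$ is ample.

Apply Proposition~\ref{prop:diagonal} with $\tau=(p+1)^{-1/(n+1)}$, so that
\[
(p+1)\tau=\tau^{-n}=(p+1)^{n/(n+1)}.
\]
The classes $B_i$ are nef and $\rho\geq2$. Hence $\pi_1^*B_1'+\pi_2^*B_2'-E$ is nef for $B_i'=\frac\rho2B_i$. We have
\[
n(p+1)B_1'=(\kappa_p-1)K_X+\theta H,\qquad nB_2'=(\kappa_p-1)K_X+\tau\theta H,
\]
where $\theta=n(n+1)(p+1)(1+\tau)/2<\eps(A)$. The two classes in Proposition~\ref{prop:vanishing} are then $(\eps(A)-\theta)H$ and $(\eps(A)-\tau\theta)H$. Both are ample, so \eqref{eq:green} holds and $L$ satisfies $N_p$.
\end{proof}

\begin{corollary}[Koszul property]
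\label{cor:koszul}
If $A=L-(n+1)K_X$ is ample and $\eps(A)>2n(n+1)$, then the section ring of $L$ is Koszul.
\end{corollary}

\begin{proof}
As above, $L$ is ample. Let $\II_i$ be the ideal of $\{x_i=x_{i+1}\}\subset X^r$. By \cite[Proposition~1.9]{IM}, it suffices to show that
\[
H^1\bigl(X^r,\II\otimes(L\boxtimes\dots\boxtimes L\boxtimes L^{\otimes q})\bigr)=0
\]
for all $r\geq2$ and $q\geq1$, where $\II$ is $\II_1\cdots\II_{r-1}$ or $\II_{r-1}$.

Let $\sigma\colon W\to X^r$ be the fiber product of the blow-ups of the diagonals occurring in $\II$, with exceptional divisors $E_i$. Locally, the differences $x_i-x_{i+1}$ that vanish at a point are part of a coordinate system. So $W$ is smooth, $K_{W/X^r}=(n-1)\sum E_i$, and $R\sigma_*\OO_W(-\sum E_i)=\II$.

Put $B=\frac12K_X+(n+1)A/\eps(A)$. By Proposition~\ref{prop:diagonal} with $\tau=1$, both $B$ and $\pi_1^*B+\pi_2^*B-E$ are nef. Each factor of $X^r$ occurs in at most two of the diagonals, and $L-K_X-2nB$ is ample. Kawamata--Viehweg vanishing on $W$ now applies as in Proposition~\ref{prop:vanishing}.
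\end{proof}

\begin{corollary}[Uniform bound]
\label{cor:uniform}
There is an explicit integer $m(n)$ with the following property. For every ample line bundle $A$ on a smooth projective $n$-fold and every $m\geq m(n)$, the line bundle $(\lfloor n/2\rfloor+2)K_X+mA$ satisfies $N_0$.
\end{corollary}

\begin{proof}
Demailly proved that $2K_X+m_sA$ generates $s$-jets at every point for $m_s=2+\binom{3n+2s-1}{n}$ \cite{Dem96}. Its Seshadri constant is then at least $s$. Take $s=4n(n+1)+1$ and $m(n)=m_s$. The number $\eta=\lfloor n/2\rfloor+2-\kappa_0$ is $\frac12$ or $1$. For $m\geq m_s$, the class
\[
\eta K_X+mA=\frac\eta2(2K_X+m_sA)+\Bigl(m-\frac{\eta m_s}2\Bigr)A
\]
is ample, with Seshadri constant at least $s/4>n(n+1)$. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}[Status and relation with previous work]
We know of no earlier criterion for $N_p$ in terms of Seshadri constants of points that holds on arbitrary varieties. The reduction of syzygies to vanishing along diagonals is due to Green \cite{Green}, and Proposition~\ref{prop:vanishing} is a variant of arguments in \cite{BEL,LPP}. The new ingredient is Proposition~\ref{prop:diagonal}. Taking the degree of a generically generated bundle of jets is a classical device, familiar from the Pl\"ucker formulas and from proofs of Dyson's lemma.

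For comparison with Corollary~\ref{cor:uniform}, combining \cite{EL} with \cite{Dem96} gives normal generation with coefficient $2n+3$ on $K_X$. Combining \cite{BL} with \cite{OpenAI} gives $n+2$.
\end{remark}

\section{Proof of Theorem 2}

\subsection{From degrees to Seshadri constants}

The next lemma follows the differentiation method of Demailly \cite{Dem93} and Ein--Lazarsfeld--Nakamaye \cite{ELN}. That method needs a nef twist of $T_X$. Corollary~\ref{cor:cotangent} will supply one at the scale of the unknown Seshadri constant.

\begin{lemma}
\label{lem:bootstrap}
Let $B$ be an ample $\QQ$-class such that $T_X\langle2n^2B\rangle$ is nef. Suppose that $B^{\dim V}\cdot V\geq(2n)^{6n}$ for every irreducible subvariety $V$ of positive dimension. Then $\eps(B)\geq2$.
\end{lemma}

\begin{proof}
Put $\lambda=1+3n^3$ and $s=2\lambda+n$. Then
\begin{equation}
\label{eq:constants}
\lambda^n(s^n+1)\leq(3\lambda^2)^n\leq(48n^6)^n<(2n)^{6n}.
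\end{equation}
Fix a point $x$ and an irreducible curve $\Gamma\ni x$. For a linear system $U$, let $U^{[n]}$ be its moving self-intersection number, that is, the number of points outside the base locus in the intersection of $n$ general members. Equivalently, it is the top self-intersection of the moving part on a resolution. It does not decrease when $U$ is enlarged.

The class $B-sE_x$ has volume at least $B^n-s^n>0$. Volume is the upper limit of normalized moving self-intersection numbers \cite[Theorem~11.4.11]{PAG}. Hence there are arbitrarily large and divisible $k$ such that $U=H^0(X,\OO_X(kB)\otimes\mm_x^{ks})$ satisfies
\[
U^{[n]}\geq k^n(B^n-s^n-1).
\]

Put $D=3n^3kB$, and let $\mathcal D^j$ be the bundle of differential operators of order at most $j$ on $\OO_X(kB)$. We claim that $\mathcal D^j\otimes D$ is globally generated for all $j\leq nk$ when $k$ is large. The canonical bundle of $\PP(T_X)$ is $\OO(-n)$. By Kodaira vanishing on $\PP(T_X)$, the bundle $\Sym^iT_X\otimes D'$ has no higher cohomology whenever $D'-2n^2(i+n)B$ is ample. Fix a very ample divisor $G$. For large $k$ this condition holds for all $D'=D-qG$ with $0\leq q\leq n$ and all $i\leq nk$. Since $\mathcal D^j$ is filtered with quotients $\Sym^iT_X$ for $i\leq j$, the bundle $\mathcal D^j\otimes D$ is $0$-regular. This proves the claim.

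Let $U_j\subset H^0(X,\lambda kB)$ be spanned by the sections obtained by applying $H^0(\mathcal D^j\otimes D)$ to $U$. Its base locus is the set of points where all sections of $U$ vanish to order greater than $j$. Moreover, $U_j$ contains $U\cdot H^0(D)$. If $M$ is the moving part of $U$ on a resolution, then $M$ is nef and $kB-M$ is effective, so $M^i\cdot(kB)^{n-i}\geq M^n$. Therefore
\begin{equation}
\label{eq:lower}
U_j^{[n]}\geq(M+D)^n\geq\lambda^nM^n\geq(\lambda k)^n(B^n-s^n-1).
\end{equation}

Let $Z_i\subsetneq X$ be the base locus of $U_{ik-1}$, so that $Z_1\supset\dots\supset Z_n$. Suppose that $\Gamma\subset Z_n$. Choose a nested chain of irreducible components of the $Z_i$ containing $\Gamma$. Their dimensions lie between $1$ and $n-1$, so some $V$ is a component of both $Z_i$ and $Z_{i+1}$. Put $d=\dim V$. Every member of $U_{ik-1}$ has multiplicity at least $k$ along $V$.

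Intersect $n$ general members of $U_{ik-1}$ one at a time, discarding at each step the components contained in $Z_i$. The discarded cycles are effective. Since $V$ is a component of $Z_i$, it is discarded at step $n-d$, with coefficient at least $k^{n-d}$. Taking degrees with respect to $\lambda kB$ gives
\[
U_{ik-1}^{[n]}\leq(\lambda k)^nB^n-k^{n-d}(\lambda k)^d\,B^d\cdot V.
\]
Together with \eqref{eq:lower}, this yields $B^d\cdot V\leq\lambda^n(s^n+1)$, which is impossible by \eqref{eq:constants}.

Hence some member of $U_{nk-1}$ does not contain $\Gamma$. It has multiplicity at least $k(s-n)=2\lambda k$ at $x$, so $B\cdot\Gamma\geq2\mult_x\Gamma$.
\end{proof}

\subsection{Varieties with nef anticanonical class}

\begin{proof}[Proof of Theorem~\ref{thm:CY}]
For (1), let $\theta$ be the stated lower bound for $\eps(L)$. Apply Proposition~\ref{prop:diagonal} with $H=L/\eps(L)$ and $\tau=(p+1)^{-1/n}$. Both $n(p+1)B_1$ and $nB_2$ have the form $\theta H+\alpha K_X$ with $\alpha>0$. The classes in Proposition~\ref{prop:vanishing} then have the form $(\eps(L)-\theta)H-(1+\alpha)K_X$. They are ample, so $L$ satisfies $N_p$.

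For (2), the inequality $\eps(L)\leq\mu(L)$ is standard \cite[Proposition~5.1.9]{PAG}. Suppose that $\eps(L)<(2n)^{-6n}\mu(L)$. Choose a rational multiple $B$ of $L$ with $1\leq\eps(B)<2$. Then $\mu(B)>(2n)^{6n}$. By Corollary~\ref{cor:cotangent}, the twisted bundle $\Omega_X\langle K_X+2(n+1)B\rangle$ is nef. So is its $(n-1)$-st exterior power
\[
T_X\langle nK_X+2(n^2-1)B\rangle.
\]
Since $-K_X$ and $B$ are nef, $T_X\langle2n^2B\rangle$ is nef. Lemma~\ref{lem:bootstrap} gives $\eps(B)\geq2$, a contradiction.

Finally, if $\mu(L)\geq(2n)^{6n+2}(p+1)$, then $\eps(L)\geq4n^2(p+1)>n(n+1)(p+1)\geq\theta$, and (1) applies.
\end{proof}

\begin{remark}[Comparison with the abelian and surface cases]
On abelian varieties the bound $n(p+2)$ of \cite{LPP} is smaller than ours, but the ratio of the two tends to $1$ as $p\to\infty$. For surfaces with numerically trivial canonical class, criteria for $N_p$ in terms of degrees are known with much better constants \cite{KL,AKL}. Theorem~\ref{thm:CY}(2) gives a criterion of this kind in every dimension.
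\end{remark}

\section{Sharpness}
\label{sec:sharp}

We do not claim that the constants in the two theorems are optimal. The linear growth in Theorem~\ref{thm:CY} is, however, necessary. Let $X=C^n$ with $C$ an elliptic curve, and let $L$ be a box product of line bundles of degree $p+2$. Then $\eps(L)=\mu(L)=p+2$. On a coordinate curve, a divisor of the restricted linear system has length $p+2$ and imposes at most $p+1$ conditions on $H^0(X,L)$. Thus $L$ is not $(p+1)$-very ample, and so it fails $N_p$ \cite{EGHP}.

The coefficient of $K_X$ in Corollary~\ref{cor:cotangent}, and hence in Proposition~\ref{prop:diagonal} for $\tau=1$, is optimal. Let $X\to\PP^n$ be a double cover branched along a smooth hypersurface of degree $2b$, and let $H$ be the pull-back of a hyperplane. Then $\eps(H)\geq1$ and $K_X=(b-n-1)H$. On the ramification divisor $R$, the bundle $\Omega_X$ has the quotient $\OO_R(-bH)$. If $\Omega_X\langle\alpha K_X+\beta H\rangle$ is nef for all $b$, with $\alpha$ and $\beta$ fixed, then $\alpha\geq1$.

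The proof of Theorem~\ref{thm:main} gives the vanishing \eqref{eq:green}, which is stronger than $N_p$. For this vanishing, the coefficient $\kappa_p$ must grow at least like $\sqrt p$.

\begin{proposition}
\label{prop:sharp}
Let $a\geq1$, $p>4a^2$ and $m\geq3a+1$ be integers. There are a smooth rational surface $S$ and an ample free line bundle $A$ on $S$ such that $L=aK_S+mA$ is very ample, but
\[
H^1\bigl(S,M_L^{\otimes(p+1)}\otimes L^{\otimes q}\bigr)\neq0
\]
for some $q\geq1$. Here $\eps(L-aK_S)\geq m$.
\end{proposition}

\begin{proof}
Put $e=2a$. On the Hirzebruch surface $\mathbb F_b$, let $\delta$ be the negative section and let $\phi$ be the class of a fiber. Choose a general section $\gamma\in|\delta+(e+1)b\phi|$; it meets $\delta$ transversally in $eb$ points. The class $e\delta+\gamma=(e+1)(\delta+b\phi)$ is free. A general member $\gamma'$ of it is disjoint from $\delta$ and meets $\gamma$ transversally in $(e+1)^2b$ points.

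Let $S$ be the blow-up of these points, and keep the same names for strict transforms. The pencil spanned by $e\delta+\gamma$ and $\gamma'$ becomes free; let $\psi$ be its class. It has positive degree on every component of every fiber of the ruling. Hence $A=\phi+\psi$ is ample and free, and in particular $\eps(A)\geq1$. By Reider's theorem, $K_S+3A$ is free and $K_S+4A$ is very ample, so $L$ is very ample. On $S$ we have $\delta^2=-b$, $\gamma^2=-e^2b$ and $A\cdot\delta=A\cdot\gamma=1$. Adjunction gives
\[
L\cdot\delta=a(b-2)+m,\qquad L\cdot\gamma=a(e^2b-2)+m.
\]

Let $f,g\colon\PP^1\to S$ be the sections of the ruling with images $\gamma$ and $\delta$. The composite
\[
f^*M_L\longrightarrow H^0(S,L)\otimes\OO_{\PP^1}\longrightarrow g^*L
\]
is nonzero because $L$ separates points. It vanishes at the $eb$ points where $f=g$. Hence $f^*(M_L^{\otimes p}\otimes L)$ has a quotient line bundle of degree at most
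\[
p(L\cdot\delta-eb)+L\cdot\gamma=(p+1)(m-2a)-ab(p-4a^2).
\]
This is negative for large $b$, and then $M_L^{\otimes p}\otimes L$ is not globally generated.

If the stated groups vanished for all $q\geq1$, the module $\bigoplus_{q\geq1}H^0(M_L^{\otimes p}\otimes L^{\otimes q})$ would be generated in degree one over $\Sym H^0(S,L)$. Since $M_L^{\otimes p}\otimes L^{\otimes q}$ is globally generated for large $q$, so would be $M_L^{\otimes p}\otimes L$. This is a contradiction.
\end{proof}

\begin{remark}
For $a=1$ and $p\geq5$, Proposition~\ref{prop:sharp} shows that \eqref{eq:green} can fail for $K_S+mA$ with $A$ ample and free and $m$ arbitrarily large. The arXiv version of \cite{BL} approaches $N_p$ through this vanishing, written on the products $X^r$, and we have not been able to reconcile the two. The example does not contradict the statement of the theorem of Bangere--Lacini, because $N_p$ involves only the exterior powers of $M_L$. None of our proofs uses \cite{BL}.
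\end{remark}

\end{document}
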